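\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem*{thm}{Main Theorem}
\newtheorem*{lem}{Main Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\mend}{\mathrm{end}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\hcrit}{\hat h_{\mathrm{crit}}}
\newcommand{\hrel}{\hat h_{\mathrm{rel}}}

\begin{document}
\title{Boundedness of Mandelbrot Loci of Regular Polynomial Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
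We study divergence in the moduli space of regular polynomial endomorphisms of $\C^k$. In every dimension and degree, we prove that (i) the map at infinity and the sum of the Lyapunov exponents together define a proper map, so the Mandelbrot locus is proper over the moduli space of maps at infinity, and (ii) the relative critical height is a relative moduli height. These results settle a question and a conjecture of Ingram. For $k=2$, we prove that the critical height is a moduli height away from the homogeneous lifts of flexible Latt\`es maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the analogue, in several complex variables, of the compactness of the Mandelbrot set.

Fix $k,d\ge2$. Write a polynomial map of $\C^k$ of degree $d$ as $f=f_d+\dots+f_0$, with $f_j$ homogeneous of degree $j$. The map is \emph{regular} if $f_d^{-1}(0)=\{0\}$. It then extends to an endomorphism of $\PP^k$, and $f_d$ induces an endomorphism $f_\Pi$ of the hyperplane at infinity $\Pi\simeq\PP^{k-1}$. Let $\Pol_d^k$ be the space of regular maps, $\pol_d^k$ its quotient by affine conjugacy, and $\mend_d^{k-1}$ the moduli space of degree $d$ endomorphisms of $\PP^{k-1}$. Restriction to $\Pi$ defines
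\[
\pi:\pol_d^k\to\mend_d^{k-1}.
\]
A subset of either moduli space is \emph{bounded} if it has compact closure.

Let $L$ denote the sum of the Lyapunov exponents of the equilibrium measure. It is a continuous plurisubharmonic function of the map \cite{BB,DS}. Bedford and Jonsson \cite[Theorem 3.2]{BJ} proved that
\begin{equation}\label{eq:BJ}
\ell(f):=L(f)-L(f_\Pi)-\log d=\int G_f\,d\mu_{\mathrm{crit}}\ \ge\ 0,
\end{equation}
where $G_f$ is the escape rate and $\mu_{\mathrm{crit}}$ is a natural measure on the critical set. Following Ingram \cite{In20}, we regard
\[
\mathcal M:=\{[f]\in\pol_d^k:\ell(f)=0\}
\]
as the \emph{Mandelbrot locus}. It contains the homogeneous maps and the postcritically finite maps. In one variable, $\ell$ is the sum of the escape rates of the critical points and $\mathcal M$ is the connectedness locus.

\vskip 0.1in
\noindent{\bf Boundedness results.} Branner and Hubbard \cite{BH} proved that the connectedness locus of polynomials of a given degree is compact. For rational maps, bounded hyperbolic components were found by Epstein \cite{Ep}, by Nie and Pilgrim \cite{NP,NP2}, and by Dudko and Luo \cite{DL}. In several variables, Favre \cite{Fa} described the growth of $L$ in a one-parameter degeneration by a non-Archimedean Lyapunov exponent; this leaves open when that exponent is positive. Ingram \cite{In20} proved that $\ell$ is proper, for fixed $A$, on the family $z\mapsto A(z_1^d,\dots,z_k^d)+b$. He asked whether $\pi:\mathcal M\to\mend_d^{k-1}$ is proper in general \cite[Question 9]{In20}.

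\vskip 0.1in
\noindent{\bf Height results.} The arithmetic counterpart of $L$ is the \emph{critical height} $\hcrit$, the canonical height of the critical divisor. Silverman \cite{Si12} conjectured, and Ingram \cite{In18} proved, that on $\PP^1$ it is comparable to an ample height on moduli space away from the Latt\`es maps. In higher dimension, Gauthier, Taflin and Vigny \cite{GTV} obtained such a comparison on a dense Zariski open set; see also Gorbovickis and Taflin \cite{GT} for polynomial maps. That open set is not explicit, and \cite{GTV} singles out the description of its complement as a main problem. For regular maps, Ingram conjectured a comparison relative to $\pi$ with no exceptional set \cite[Conjecture 8]{In20}. He proved it for the family above, and obtained related bounds for a class of monic maps in \cite{In16}.

\subsection{Main result}
We answer Ingram's question affirmatively, in a stronger form.

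\begin{thm}
For all $k,d\ge2$, the map
\[
(\pi,\ell):\pol_d^k\to\mend_d^{k-1}\times[0,\infty)
\]
is proper. In particular $\pi:\mathcal M\to\mend_d^{k-1}$ is proper.
\end{thm}

Thus a sequence of regular maps diverges in moduli space only if the maps at infinity diverge or the Lyapunov exponents blow up. As noted in \cite{In20}, it follows that no fibre of $\pi$ contains an algebraic curve of postcritically finite maps. This answers \cite[Question 10]{In20} over $\C$; we do not treat its positive characteristic case.

The Main Theorem follows from an inequality that holds at all places. The barycenter of $f^{-1}(w)$ does not depend on $w$, and we call $f$ \emph{centered} if it is $0$. Every map becomes centered after conjugation by a translation, which does not change $f_d$. With $\|\cdot\|$ the largest absolute value of a coefficient and $\Res$ the resultant, put
\[
\kappa(f)=\log^+\|f_d\|+\log^+\frac1{|\Res(f_d)|},\qquad
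M(f)=\max_{0\le j<d}\frac{\log^+\|f_j\|}{d-j}.
\]
In section \ref{growth} we define $\ell$ over any valued field. Valued fields and adelic constants are defined in section \ref{valued}; over $\C$, an adelic constant is simply a constant.

\begin{lem}
There are a constant $C$ and an adelic constant $c$, depending only on $k$ and $d$, such that every centered regular map $f$ over a valued field satisfies
\[
\frac{d-1}{d^k}\,M(f)-C\kappa(f)-c\ \le\ \ell(f)\ \le\ C\big(M(f)+\kappa(f)\big)+c.
\]
\end{lem}

\begin{proof}[Proof of the Main Theorem]
Let $Z\subset\mend_d^{k-1}$ be compact and let $B\ge0$. The map $H\mapsto[H_\Pi]$ from homogeneous regular maps to $\mend_d^{k-1}$ is open and surjective. Hence $Z$ is covered by the image of a compact set $\widetilde Z$ of homogeneous regular maps.

Suppose that $\pi([f])\in Z$ and $\ell(f)\le B$. After a linear conjugacy, $f_d$ is a scalar multiple of an element of $\widetilde Z$. After a homothety, $f_d\in\widetilde Z$, and after a translation, $f$ is also centered. Since $\kappa$ is bounded on $\widetilde Z$, the Main Lemma bounds $M(f)$ in terms of $\widetilde Z$ and $B$. So the closed set $(\pi,\ell)^{-1}(Z\times[0,B])$ lies in the image of a compact subset of $\Pol_d^k$.
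\end{proof}

\subsection{Idea of proof of the Main Lemma}
We follow the plan that Nie and Pilgrim \cite{NP}, building on Epstein \cite{Ep} and Kiwi \cite{Ki}, use for Newton maps: from a degeneration one extracts a rescaling limit, and then shows that its critical data are too constrained for it to exist.

Suppose that $f_d$ is fixed and $M\to\infty$. View the source at scale $e^{M}$ and the target at scale $e^{dM}$. In the limit we obtain a regular map $g$ that is centered and not homogeneous. If $\ell$ were $o(M)$, the branch locus of $g$ would be a cone with vertex $0$. In \cite{NP} the contradiction comes from the refined Fatou--Shishikura inequality. Here it comes from the Euler vector field, which is tangent to any cone and so lifts through $g$. The lift forces $g$ to be homogeneous. The Nullstellensatz makes this argument quantitative.

To relate $\ell$ to the branch locus we follow the coefficients of its forward images. This way of measuring the escape of a hypersurface is due to Ingram \cite{In16,In20,In22}.

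\subsection{Stable components and heights}
A \emph{stable component} is the image in moduli space of a connected component of the largest open set of maps on which $L$ is pluriharmonic. By \cite{BBD}, this is the extension of $J$-stability to higher dimension.

\begin{theorem}\label{stable}
Let $\mathcal H\subset\pol_d^k$ be a stable component that meets $\mathcal M$, for instance one that contains a homogeneous or a postcritically finite map. Then $\mathcal H\subset\mathcal M$, and $\pi(\mathcal H)$ lies in a stable component of $\mend_d^{k-1}$. Moreover, $\mathcal H$ is bounded if and only if $\pi(\mathcal H)$ is bounded.
\end{theorem}

For example, the homogeneous lift of a hyperbolic rational map $R$ is expanding on the support of its equilibrium measure, and so is stable \cite{Jo,BBD}. Its stable component in $\pol_d^2$ is therefore bounded exactly when the hyperbolic component of $R$ is. In particular, the components of \cite{Ep,DL} give bounded stable components in dimension two.

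Now let $h_{\pol}$ and $h_{\mend}$ be nonnegative ample Weil heights on the two moduli spaces. For $f$ defined over $\Qbar$, put $\hrel(f)=\hcrit(f)-\hcrit(f_\Pi)$. The next result is \cite[Conjecture 8]{In20}.

\begin{theorem}\label{relative}
For all $k,d\ge2$ there is $C>0$ such that every $f\in\Pol_d^k(\Qbar)$ satisfies
\[
C^{-1}h_{\pol}(f)-C\,h_{\mend}(f_\Pi)-C\ \le\ \hrel(f)\ \le\ C\,h_{\pol}(f)+C.
\]
\end{theorem}

In dimension two we can remove the term $h_{\mend}(f_\Pi)$. Let $\mathcal L\subset\pol_d^2$ be the set of classes of homogeneous maps $f$ such that $f_\Pi$ is a flexible Latt\`es map. It is empty unless $d$ is a square. Otherwise it is a finite union of curves on which $\hcrit$ vanishes and $h_{\pol}$ is unbounded, so it must be excluded.

\begin{theorem}\label{absolute}
For all $d\ge2$ there is $C>0$ such that every $f\in\Pol_d^2(\Qbar)$ with $[f]\notin\mathcal L$ satisfies
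\[
C^{-1}h_{\pol}(f)-C\ \le\ \hcrit(f)\ \le\ C\,h_{\pol}(f)+C.
\]
\end{theorem}

The difficult case is that of a nonhomogeneous map with a flexible Latt\`es map at infinity, since there $\hcrit(f_\Pi)=0$ gives no information. As in \cite{NP}, curve selection reduces the estimate we need to one-parameter families. We prove it for such families at a repelling fixed point in the Berkovich line.

\subsection{Outline}
Section \ref{pre} fixes notation and collects algebraic facts. Section \ref{growth} estimates the forward images of a hypersurface, and section \ref{cone} constrains the rescaling limits. The Main Lemma and Theorem \ref{stable} are proved in section \ref{bounded}, and Theorem \ref{relative} in section \ref{heights}. Section \ref{Berk} treats degenerations with a Latt\`es map at infinity, and section \ref{final} deduces Theorem \ref{absolute}.

\section{Algebraic preliminaries}\label{pre}

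\subsection{Valued fields}\label{valued}
A \emph{valued field} will mean an algebraically closed field $K$ of characteristic zero, with a nontrivial absolute value whose restriction to $\Q$ is the usual one, a standard $p$-adic one, or the trivial one. Examples are $\C$, $\C_p$, and the completed field $\LL$ of Puiseux series over $\C$.

An \emph{adelic constant} is a number $c\ge0$ that depends on $K$ only through this restriction, and that vanishes for the trivial restriction and for all but finitely many $p$. We write $C$ for positive constants independent of $K$, and $c$ for adelic constants. Both may change from line to line. Unless a subscript says otherwise, they depend only on $k$, $d$ and the chosen Weil heights.

We give $K^k$ the maximum norm and put $B(s)=\{\|z\|\le e^s\}$. Let $P\in K[z_1,\dots,z_k]$ be nonzero of degree $\delta$. We write $P^{(i)}$ for its homogeneous part of degree $i$, and set
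\[
P^{\tp}=P^{(\delta)},\qquad \phi_P(s)=\log\sup_{B(s)}|P|.
\]
The inequalities of Cauchy, Bernstein and Gelfond give
\begin{gather}
\log\|P^{(i)}\|+is\le\phi_P(s),\qquad \phi_P(0)\le\log\|P\|+c\delta,\label{eq:cauchy}\\
0\le\phi_P(s')-\phi_P(s)\le(s'-s)\delta\quad\text{for }s\le s',\label{eq:bernstein}\\
\phi_P(s)+\phi_Q(s)\le\phi_{PQ}(s)+c\deg(PQ).\label{eq:gelfond}
\end{gather}
See \cite[\S1.6]{BG} for the last one. When $K$ is non-Archimedean, $\phi_P$ is the logarithm of a Gauss norm, and these hold with $c=0$.

\subsection{Pushing forward polynomials}
The space $\Pol_d^k$ is the smooth affine variety over $\Q$ defined by $\Res(f_d)\ne0$. The self-map $(f,z)\mapsto(f,f(z))$ of $\Pol_d^k\times\mathbb A^k$ is finite and flat of degree $d^k$. Hence the norm
\[
(N_fP)(w)=\prod_{f(z)=w}P(z),
\]
taken with multiplicities, is a polynomial in $w$. Its coefficients are regular functions of $f$ and $P$, defined over $\Q$, and its divisor is $f_*\operatorname{div}P$. The norm is multiplicative, and
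\begin{equation}\label{eq:norm}
N_{f^n}=(N_f)^n,\qquad N_f(Q\circ f)=Q^{d^k},\qquad P\ \text{divides}\ (N_fP)\circ f.
\end{equation}

For $P$ of degree $\delta$, define the rescalings
\[
f_{[\lambda]}(z)=\lambda^df(z/\lambda)=\sum_j\lambda^{d-j}f_j(z),\qquad P_{[\lambda]}(z)=\lambda^\delta P(z/\lambda).
\]
They are polynomial in $\lambda$, with values $f_d$ and $P^{\tp}$ at $\lambda=0$. We have
\begin{equation}\label{eq:scale}
\big(N_{f_{[\lambda]}}P_{[\lambda]}\big)(w)=\lambda^{d^k\delta}\,(N_fP)(w/\lambda^d).
\end{equation}
Letting $\lambda\to0$ shows that
\begin{equation}\label{eq:top}
\deg N_fP=d^{k-1}\deg P,\qquad (N_fP)^{\tp}=N_{f_d}(P^{\tp}).
\end{equation}

Let $J_f=\det Df$. Since $f_d$ is finite and the characteristic is zero, $J_{f_d}\ne0$. So $J_f$ has degree $k(d-1)$ and top part $J_{f_d}$. The \emph{discriminant} $\Delta_f=N_fJ_f$ has degree $\delta_0:=k(d-1)d^{k-1}$, and its zero set is the branch locus of $f$. By \eqref{eq:scale},
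\begin{equation}\label{eq:disc}
\Delta_{f_{[\lambda]}}^{(i)}=\lambda^{d(\delta_0-i)}\Delta_f^{(i)}.
\end{equation}

\subsection{Centered maps}
\begin{lemma}\label{center}
The barycenter $b(f)=d^{-k}\sum_{f(z)=w}z$ is independent of $w$ and is a regular function of $f$. Moreover:
\begin{enumerate}
\item $b(A'\circ f\circ A^{-1})=A(b(f))$ for all affine automorphisms $A,A'$;
\item $b(f^n)=b(f)$;
\item if $f_{d-1}=0$, then $b(f)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum is a trace, so it is a regular function $b(f,w)$ of $(f,w)$. We have $b(f_{[\lambda]},w)=\lambda\,b(f,w/\lambda^d)$, and the left side is regular at $\lambda=0$. As $d\ge2$, this forces independence of $w$. Statements (1) and (2) follow at once. We also get $b(f_{[\lambda]})=\lambda b(f)$, and so $b(f_d)=0$. If $f_{d-1}=0$, then $f_{[\lambda]}=f_d+O(\lambda^2)$. Hence $\lambda b(f)=O(\lambda^2)$, which proves (3).
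\end{proof}

The centered maps form a closed subvariety of $\Pol_d^k$, and $\pol_d^k$ is its quotient by $\mathrm{GL}_k$. Endomorphisms of projective space of degree at least two have finite automorphism groups \cite{Le}. So $\pol_d^k$, like $\mend_d^{k-1}$, is an affine geometric quotient.

\subsection{Curve selection}
Let $V$ be a variety over $\Q$. A \emph{size function} on $V$ is an expression $r\log\max_i|u_i|$, where $r$ is a positive rational number and the $u_i$ are finitely many regular functions. It can be evaluated on $V(K)$ for every valued field $K$. Sums and maxima of size functions are size functions.

The following lemma is a form of the valuative criterion for integral dependence \cite{LT}. It says that inequalities between size functions may be tested on one-parameter families.

\begin{lemma}\label{selection}
Let $U,U'$ be size functions with $U\le U'$ on $V(\LL)$. Then there is an adelic constant $c_{U,U'}$ such that $U\le U'+c_{U,U'}$ on $V(K)$ for every valued field $K$.
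\end{lemma}

\begin{proof}
After clearing denominators and treating the terms of $U$ one at a time, we may assume that $U=\log|u_0|$ and $U'=\log\max_{1\le i\le n}|u_i|$. Let $Z\subset\PP^n$ be the closure of the image of $\{u_0\ne0\}$ under $[u_0:\dots:u_n]$, and let $o=[1:0:\dots:0]$.

Suppose that $o\in Z$. Curve selection gives a meromorphic arc $t\mapsto x(t)$ in $\{u_0\ne0\}$ whose image tends to $o$ as $t\to0$. This arc is a point of $V(\LL)$ at which $|u_i|<|u_0|$ for all $i\ge1$, contrary to the hypothesis.

So some form over $\Q$ vanishes on $Z$ but not at $o$. On $\{u_0\ne0\}$ this gives an identity
\[
u_0^\nu=\sum_{i=1}^\nu G_i(u_1,\dots,u_n)\,u_0^{\nu-i},
\]
with $G_i$ a form of degree $i$ over $\Q$. The usual bound for the roots of a monic polynomial completes the proof.
\end{proof}

\section{Growth of hypersurfaces under iteration}\label{growth}

In this section $f$ is a regular map over a valued field, not necessarily centered, and we write $\kappa=\kappa(f)$ and $M=M(f)$. The point of the first two lemmas is that their error terms do not involve $M$.

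\begin{lemma}\label{balls}
There is $\rho=C\kappa+c$ such that for all $s\ge M$,
\[
f(B(s))\subset B(ds+\rho),\qquad f^{-1}(B(ds))\subset B(s+\rho).
\]
\end{lemma}

\begin{proof}
For $j<d$ we have $\|f_j(z)\|\le e^{c+(d-j)M}\|z\|^j$, and $\|f_d(z)\|\le e^{c+\kappa}\|z\|^d$. This gives the first inclusion.

For each $i$, some power of $z_i$ times $\Res(f_d)$ lies in the ideal generated by the components of $f_d$ over the ring of integer polynomials in $z$ and the coefficients. Hence $\|f_d(z)\|\ge e^{-C\kappa-c}\|z\|^d$. If $\log\|z\|>M+\rho$, then $\|f(z)-f_d(z)\|<e^{c-\rho}\|z\|^d$. For a suitable $\rho=C\kappa+c$, it follows that $\log\|f(z)\|\ge d\log\|z\|-\rho$ for such $z$. So $\log\|z\|>s+\rho$ implies $\log\|f(z)\|>ds$.
\end{proof}

The lower bound in the next lemma is obtained from the upper bound by passing to the residual divisor, as in Ingram's work on heights of divisors \cite{In22}.

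\begin{lemma}\label{step}
If $P\ne0$ has degree $\delta$ and $s\ge M$, then
\[
\big|\phi_{N_fP}(ds)-d^k\phi_P(s)\big|\le(C\kappa+c)\delta.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{balls} and \eqref{eq:bernstein},
\begin{equation}\label{eq:upper}
\phi_{N_fP}(ds)\le d^k\phi_P(s+\rho)\le d^k\phi_P(s)+d^k\rho\delta.
\end{equation}
Write $(N_fP)\circ f=PQ$. Then $\deg Q=(d^k-1)\delta$, and $N_fQ=(N_fP)^{d^k-1}$ by \eqref{eq:norm}. Applying \eqref{eq:upper} to $Q$ gives
\[
(d^k-1)\,\phi_{N_fP}(ds)\le d^k\phi_Q(s)+(C\kappa+c)\delta.
\]
By \eqref{eq:gelfond}, Lemma \ref{balls} and \eqref{eq:bernstein},
\[
\phi_P(s)+\phi_Q(s)\le\phi_{N_fP}(ds+\rho)+c\delta\le\phi_{N_fP}(ds)+(C\kappa+c)\delta.
\]
Multiply the last inequality by $d^k$ and add the previous one. The result is $d^k\phi_P(s)\le\phi_{N_fP}(ds)+(C\kappa+c)\delta$.
\end{proof}

\begin{proposition}\label{limit}
Let $P\ne0$ have degree $\delta$. The limit
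\[
\Lambda_f(P)=\lim_{n\to\infty}d^{-kn}\log\|N_{f^n}P\|
\]
exists and has the following properties.
\begin{enumerate}
\item $\Lambda_f(PQ)=\Lambda_f(P)+\Lambda_f(Q)$, $\ \Lambda_f(N_fP)=d^k\Lambda_f(P)$, and $\Lambda_f(P\circ f)=\Lambda_f(P)$.
\item $\big|\Lambda_f(P)-\log\|P\|\big|\le\big(C(\kappa+M)+c\big)\delta$.
\item $\Lambda_f(P)\ge\phi_P(M)-\delta M-(C\kappa+c)\delta$.
\item $\Lambda_f(P)\ge\Lambda_{f_d}(P^{\tp})$.
\item If $K=\C$, then $\Lambda_f(P)=\int\log|P|\,d\mu_f$, where $\mu_f$ is the equilibrium measure.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $P_n=N_{f^n}P$, of degree $\delta_n=d^{(k-1)n}\delta$. Note that $\sum_{n\ge0}d^{-k(n+1)}\delta_n\le\delta$. Lemma \ref{step} at $s=M$, together with \eqref{eq:cauchy} and \eqref{eq:bernstein}, gives
\[
\big|\log\|P_{n+1}\|-d^k\log\|P_n\|\big|\le\big(C(\kappa+M)+c\big)\delta_n.
\]
A telescoping sum proves the existence of the limit and (2). Statement (1) follows from \eqref{eq:gelfond} and \eqref{eq:norm}, and (4) follows from \eqref{eq:top}.

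For (3), apply Lemma \ref{step} to $P_n$ at $s=d^nM$ and telescope again:
\[
d^{-kn}\phi_{P_n}(d^nM)\ge\phi_P(M)-(C\kappa+c)\delta.
\]
On the other hand, $\phi_{P_n}(d^nM)\le\log\|P_n\|+c\delta_n+d^{kn}\delta M$. Letting $n\to\infty$ proves (3).

For (5), the identity $f^*\mu_f=d^k\mu_f$ gives $\int\log|P|\,d\mu_f=d^{-kn}\int\log|P_n|\,d\mu_f$. As $Q$ ranges over nonconstant polynomials, the plurisubharmonic functions $(\deg Q)^{-1}\log(|Q|/\|Q\|)$ are locally uniformly bounded above, and their maxima on $B(0)$ are nonnegative. So they are bounded in $L^1_{\mathrm{loc}}$. The measure $\mu_f=(dd^cG_f)^k$ has compact support and continuous potential. By the Chern--Levine--Nirenberg inequality, these functions are bounded in $L^1(\mu_f)$. Hence $\int\log|P_n|\,d\mu_f=\log\|P_n\|+O(\delta_n)$, and (5) follows.
\end{proof}

Over any valued field we now define
\[
L(f)=\Lambda_f(J_f),\qquad \ell(f)=L(f)-L(f_d).
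\]
By Proposition \ref{limit}(4), $\ell(f)\ge0$. Over $\C$, Proposition \ref{limit}(5) shows that $L(f)$ is the sum of the Lyapunov exponents. For a homogeneous map the integral in \eqref{eq:BJ} vanishes, so that $L(f_d)=L(f_\Pi)+\log d$. Thus both definitions agree with those of the introduction.

\section{Constraints on rescaling limits via the branch locus}\label{cone}

A polynomial in one variable whose only critical value is $0$ is a power of an affine function. The following proposition extends this to all dimensions. It uses the classical fact that vector fields tangent to the branch locus lift.

\begin{proposition}\label{euler}
Let $g\in\Pol_d^k(\C)$ be centered. If $\Delta_g$ is homogeneous, then $g=g_d$.
\end{proposition}

\begin{proof}
The branch locus $V=\{\Delta_g=0\}$ is a cone, so the Euler field $\sum w_i\,\partial/\partial w_i$ is tangent to $V$ at its smooth points. The pullback of this field by $g$ is the rational vector field
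\[
X(z)=Dg(z)^{-1}g(z)=\frac{\operatorname{adj}(Dg(z))\,g(z)}{J_g(z)},
\]
which is regular off the critical set.

Near a general point of any component of the critical set, there are local coordinates $\zeta$ in the source and $\omega$ in the target in which
\[
g(\zeta)=(\zeta_1^\nu,\zeta_2,\dots,\zeta_k),\qquad V=\{\omega_1=0\}.
\]
A holomorphic field tangent to $V$ has the form $\omega_1a_1\,\partial_{\omega_1}+\sum_{i\ge2}a_i\,\partial_{\omega_i}$. Its pullback is $\nu^{-1}\zeta_1(a_1\circ g)\,\partial_{\zeta_1}+\sum_{i\ge2}(a_i\circ g)\,\partial_{\zeta_i}$, which is holomorphic. So $X$ has no polar divisor, and is therefore a polynomial vector field.

By Euler's identity $Dg_d(z)z=d\,g_d(z)$, the top part of the numerator of $X$ is $J_{g_d}(z)\,z/d$. The top part of the denominator is $J_{g_d}$. Hence $X(z)=(z-z_0)/d$ for some $z_0\in\C^k$, that is,
\[
Dg(z)(z-z_0)=d\,g(z).
\]
This says that $g$ is homogeneous of degree $d$ in $z-z_0$, so $g(z)=g_d(z-z_0)$. Then $g^{-1}(0)=\{z_0\}$, and $z_0=b(g)=0$.
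\end{proof}

We now apply this to rescalings. Every regular function $a$ on $\Pol_d^k$ defined over $\Q$ is a polynomial in the coefficients and in $1/\Res(f_d)$, and so satisfies
\begin{equation}\label{eq:regular}
\log|a(f)|\le C_a\big(\kappa(f)+M(f)\big)+c_a.
\end{equation}

\begin{proposition}\label{large}
Let $f$ be a centered regular map over a valued field, with $M=M(f)>0$. Then for some $i<\delta_0$,
\[
\log\|\Delta_f^{(i)}\|\ge d(\delta_0-i)M-C\kappa(f)-c.
\]
\end{proposition}

\begin{proof}
Let $u_1,\dots,u_n$ be the coefficients of the $\Delta^{(i)}$ with $i<\delta_0$, viewed as regular functions on the variety of centered maps. Let $u$ be any coefficient of a homogeneous part of the map of degree less than $d$. By Proposition \ref{euler}, $u$ vanishes wherever all the $u_l$ vanish. By the Nullstellensatz there is an identity
\begin{equation}\label{eq:null}
u^\nu=\sum_la_lu_l
\end{equation}
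on this variety, with $a_l$ regular and defined over $\Q$. We fix one such identity for each of the finitely many $u$.

Since $K$ is algebraically closed, there is $\lambda\in K$ with $|\lambda|=e^{-M}$. The map $g=f_{[\lambda]}$ is centered and has $g_d=f_d$. All its lower order coefficients have absolute value at most $1$, and one of them, say $u$, has absolute value $1$. In particular $M(g)=0$ and $\kappa(g)=\kappa(f)$. Evaluating \eqref{eq:null} at $g$ and using \eqref{eq:regular}, we find $i<\delta_0$ with $\log\|\Delta_g^{(i)}\|\ge-C\kappa(f)-c$. Now apply \eqref{eq:disc}.
\end{proof}

\section{Boundedness}\label{bounded}

\begin{proof}[Proof of the Main Lemma]
Write $\kappa=\kappa(f)$ and $M=M(f)$. The coefficients of $J_{f_d}$ have no common zero on the variety of homogeneous regular maps. So the Nullstellensatz and \eqref{eq:regular} give $\big|\log\|J_{f_d}\|\big|\le C\kappa+c$. Proposition \ref{limit}(2), applied to $f_d$ and to $f$, then yields
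\begin{equation}\label{eq:Lbounds}
|L(f_d)|\le C\kappa+c,\qquad L(f)\le C(\kappa+M)+c.
\end{equation}
This proves the upper bound.

If $M=0$, the lower bound holds because $\ell(f)\ge0$. Suppose that $M>0$, and take $i<\delta_0$ as in Proposition \ref{large}. By Proposition \ref{limit}(1),(3) and \eqref{eq:cauchy},
\begin{align*}
d^kL(f)=\Lambda_f(\Delta_f)
&\ge\phi_{\Delta_f}(M)-\delta_0M-C\kappa-c\\
&\ge\log\|\Delta_f^{(i)}\|-(\delta_0-i)M-C\kappa-c\\
&\ge(d-1)(\delta_0-i)M-C\kappa-c.
\end{align*}
Since $\delta_0-i\ge1$, the lower bound follows from \eqref{eq:Lbounds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Homogeneous maps lie in $\mathcal M$. Suppose that $f$ is postcritically finite, and put $P_n=N_{f^n}J_f$. Up to a scalar, $P_n$ is a product of $O(d^{(k-1)n})$ factors taken from a fixed finite set of polynomials. Gelfond's inequality for products \cite[\S1.6]{BG} gives $\log\|P_n\|-\log\|P_n^{\tp}\|=O(d^{(k-1)n})$. Hence $\ell(f)=0$.

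Let $\widetilde{\mathcal H}\subset\Pol_d^k(\C)$ be the component of the stable locus above $\mathcal H$. There $L(f)$ is pluriharmonic and $L(f_\Pi)$ is plurisubharmonic. So $-\ell$ is plurisubharmonic and nonpositive, and it vanishes at some point. By the maximum principle, $\ell\equiv0$ on $\widetilde{\mathcal H}$.

It follows that $L(f_\Pi)=L(f)-\log d$ is pluriharmonic on $\widetilde{\mathcal H}$. As $f\mapsto f_\Pi$ is a submersion, the image of $\widetilde{\mathcal H}$ is a connected open set of stable endomorphisms of $\PP^{k-1}$. The last assertion follows from the continuity of $\pi$ and the Main Theorem.
\end{proof}

\section{Proof of Theorem \ref{relative}}\label{heights}

For data defined over a number field $F$, we write $\sum_v$ for the sum over the places of $F$ with the weights $[F_v:\Q_v]/[F:\Q]$. The sum of an adelic constant is then a constant independent of $F$. For a nonzero polynomial $P$ and a regular map $f$, put
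\[
h(P)=\sum_v\log\|P\|_v\ge0,\qquad h(f)=\sum_v\log^+\|f\|_v.
\]
Since a nonzero algebraic number and its inverse have the same height,
\begin{equation}\label{eq:sums}
\sum_v\kappa_v(f)\le C\big(h(f_d)+1\big),\qquad
\sum_vM_v(f)\le h(f)\le h(f_d)+d\sum_vM_v(f).
\end{equation}

The canonical height of a divisor $D$ under an endomorphism $f$ of $\PP^k$ is $\lim d^{-kn}h(f^n_*D)$, where the height of a divisor is that of a defining form. For a regular map and $D=\operatorname{div}P$, Proposition \ref{limit}(2) allows us to exchange the limit and the sum over places. So this height is
\[
\hat h_f(P)=\sum_v\Lambda_{f,v}(P),
\]
and it satisfies
\begin{equation}\label{eq:canonical}
|\hat h_f(P)-h(P)|\le C\big(h(f)+1\big)\deg P.
\end{equation}
The invariant hyperplane $\Pi$ has canonical height zero, so $\hcrit(f)=\hat h_f(J_f)=\sum_vL_v(f)$. The form $N_{f_d^n}J_{f_d}$ defines $d^n$ times the $n$-th push-forward of the critical divisor of $f_\Pi$. Hence $\hcrit(f_d)=\hcrit(f_\Pi)\ge0$, and
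\[
0\le\hrel(f)=\sum_v\ell_v(f)\le\hcrit(f).
\]
These heights are invariant under conjugacy. Summing the Main Lemma and \eqref{eq:Lbounds} over all places, we obtain for centered $f$
\begin{equation}\label{eq:global}
h(f)\le C\big(\hrel(f)+h(f_d)+1\big),\qquad \hcrit(f)\le C\big(h(f)+1\big).
\end{equation}

To pass to moduli spaces we use a standard fact.

\begin{lemma}\label{lift}
Let $\varphi:X\to Y$ be a morphism of quasi-projective varieties over $\Qbar$, with nonnegative ample heights $h_X$ and $h_Y$. There is $C_\varphi>0$ such that:
\begin{enumerate}
\item $h_Y(\varphi(x))\le C_\varphi(h_X(x)+1)$ for all $x$;
\item if $\varphi$ is surjective, every $y$ has a preimage $x$ with $h_X(x)\le C_\varphi(h_Y(y)+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cover $X$ by finitely many open sets on which $\varphi$ is given by homogeneous polynomials. For (2), by Noetherian induction it suffices to treat a dense open subset of an irreducible $Y$. Let $X'$ be the closure of a closed point of the generic fibre. Affine coordinates on $X'$ satisfy monic equations over the function field of $Y$. Over a suitable dense open subset of $Y$, every point has a preimage in $X'$, and these equations bound its height.
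\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
By Lemma \ref{lift}(2), the class $[f]$ has a centered representative with $h(f)\le C(h_{\pol}(f)+1)$. Then \eqref{eq:global} gives
\begin{equation}\label{eq:easy}
\hrel(f)\le\hcrit(f)\le C\big(h_{\pol}(f)+1\big).
\end{equation}
By Lemma \ref{lift}(2) again, there is a homogeneous regular map $H$ with $[H_\Pi]=[f_\Pi]$ and $h(H)\le C(h_{\mend}(f_\Pi)+1)$. Choose a centered representative of $[f]$ with $f_d=H$. Lemma \ref{lift}(1) and \eqref{eq:global} give
\[
h_{\pol}(f)\le C\big(h(f)+1\big)\le C\big(\hrel(f)+h_{\mend}(f_\Pi)+1\big).\qedhere
\]
\end{proof}

\section{Berkovich dynamics over a Latt\`es map}\label{Berk}

In this section $k=2$ and $d=m^2$, with $m\ge2$.

\subsection{Normal forms}
Let $e=(e_1,e_2,e_3)$ be a triple of distinct numbers with sum zero, and put $w_e(X)=\prod(X-e_i)$. Multiplication by $m$ on the elliptic curve $Y^2=w_e(X)$ acts on the coordinate $X$ by a rational map $R_e=A_e/B_e$ of degree $d$. Here
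\[
A_e=X^d+\cdots,\qquad B_e=dX^{d-1}+\cdots
\]
lie in $\mathbb Z[X,e]$ and are homogeneous in $(X,e)$, of degrees $d$ and $d-1$ \cite[Exercise 3.7]{Si09}. Since multiplication by $m$ multiplies $dX/Y$ by $m$,
\begin{equation}\label{eq:ode}
(R_e')^2\,w_e=d\cdot w_e\circ R_e.
\end{equation}
Let $H_e(x,y)=\big(y^dA_e(x/y),\,y^dB_e(x/y)\big)$. We call $(e,f)$ a \emph{normalized pair} if $e_1-e_2=1$ and $f$ is a regular map with $f_d=H_e$.

For a normalized pair over a valued field, put $M=M(f)$ and
\[
\eta=\log^+\|e\|,\qquad \sigma=M+\eta.
\]
For a nonzero polynomial $Q=\sum q_{\alpha\beta}x^\alpha y^\beta$, put
\[
\gamma(Q)=\max_{\alpha,\beta}\big(\log|q_{\alpha\beta}|+\alpha\sigma+\beta M\big),\qquad
\theta(Q)=\gamma(Q)-\gamma(Q^{\tp})\ge0.
\]

\subsection{Expansion at the Gauss point}
The next proposition says that if $\theta(Q)$ is large, then the heights of the images of $Q$ grow at least like $(2d)^n$. This beats the error term $d^n$ in \eqref{eq:canonical}.

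\begin{proposition}\label{expansion}
For all $n,\delta\ge1$ there is an adelic constant $c_{n,\delta}$ with the following property. If $(e,f)$ is a normalized pair over a valued field, $Q$ has degree $\delta$, and $Q_n=N_{f^n}Q$, then
\[
(2d)^n\theta(Q)\le\delta\big(\log\|Q_n\|-\log\|Q_n^{\tp}\|+d^n\delta\eta\big)+c_{n,\delta}.
\]
\end{proposition}

\begin{proof}
After the negative terms are moved to the other side, this compares two size functions on the variety of triples $(e,f,Q)$. By Lemma \ref{selection}, it suffices to prove it over $\LL$ with $c_{n,\delta}=0$. We may assume that $\theta(Q)>0$. A bar will denote reduction to a residue field.

\medskip
\noindent{\bf Step 1: rescaling.} Since $e_1-e_2=1$, there is $\lambda\in\{e_1,e_2,e_3\}$ with $\log|\lambda|=\eta$. We use $(x,\lambda y)$ as new coordinates, and keep the old names for all objects. The triple $e$ is replaced by $e/\lambda$. So now $f_d=H_e$, where $\|e\|=1$ and some $e_i$ equals $1$. The lower order terms satisfy $\log\|f_j\|\le(d-j)\sigma$.

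In the new coordinates, put $\theta_s(P)=\phi_P(s)-\phi_{P^{\tp}}(s)$. This is nonincreasing in $s$, and the original $\theta(Q)$ equals $\theta_\sigma(Q)$. The change of coordinates multiplies each coefficient of $Q_n$ by a factor with absolute value in $[e^{-d^n\delta\eta},1]$. So $\theta_0(Q_n)$ is at most the expression in parentheses in the proposition. As $\sigma\ge0$, it is enough to prove
\begin{equation}\label{eq:goal}
\theta_{d^n\sigma}(Q_n)\ge(2d)^n\,\theta_\sigma(Q)/\delta.
\end{equation}

\medskip
\noindent{\bf Step 2: the rescaling limit at infinity has degree at least two.} The polynomials $A_e$ and $B_e$ have Gauss norm $1$. Their quotient reduces to a rational map $\bar R\in\C(X)$ with $\bar R(X)=X/d+O(1)$ at infinity, and \eqref{eq:ode} holds for $\bar R$ and $\bar w_e$. If $\bar R$ had degree one, it would be an affine map of slope $1/d$ permuting the roots of $\bar w_e$. Such a map has only one periodic point in $\C$, so the three roots would coincide. This is impossible, since their sum is $0$ and one of them is $1$. Hence $\deg\bar R\ge2$. In other words, the Gauss point is a repelling fixed point of $f_\Pi$.

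\medskip
\noindent{\bf Step 3: a generic point of the curve.} Give $\LL(X)$ the Gauss absolute value, and extend it to an algebraic closure. For any nonzero polynomial $P$, factor
\[
P(XY,Y)=\sum_iP^{(i)}(X,1)\,Y^i=P^{\tp}(X,1)\prod_\nu(Y-Y_\nu).
\]
Since $|P^{(i)}(X,1)|=\|P^{(i)}\|$, multiplicativity of Gauss norms gives
\begin{equation}\label{eq:roots}
\theta_s(P)=\sum_\nu\max\big(0,\log|Y_\nu|-s\big).
\end{equation}
Taking $P=Q$, we find a root $y_0$ with
\[
\log|y_0|-\sigma\ge\theta_\sigma(Q)/\delta>0.
\]
As $X$ is transcendental over $\LL$, the point $z_0=(Xy_0,y_0)$ is a generic point of an irreducible component $D$ of $\{Q=0\}$. The function field of $D$ is $E=\LL(X,y_0)$.

Write $z_n=f^n(z_0)=(X_ny_n,y_n)$. We claim that
\[
|X_n|=1,\qquad \bar X_n=\bar R^{\,n}(\bar X),\qquad |y_n|=|y_0|^{d^n}.
\]
Suppose this holds for $n$. Then $\bar X_n$ is transcendental over $\C$, so $|A_e(X_n)|=|B_e(X_n)|=1$. Both coordinates of $f_d(z_n)$ therefore have absolute value $|y_n|^d$. For $j<d$ we have $\|f_j(z_n)\|\le e^{(d-j)\sigma}|y_n|^j<|y_n|^d$. The claim for $n+1$ follows.

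\medskip
\noindent{\bf Step 4: counting roots.} The absolute value restricts to the Gauss absolute value on $F=\LL(X_n)$, whose residue field is $\C(\bar X_n)$. The residue field of $E$ contains $\C(\bar X)$, which has degree $(\deg\bar R)^n\ge2^n$ over $\C(\bar X_n)$. So the completion of $E$ has degree at least $2^n$ over that of $F$. Let $\chi\in F[Y]$ be the characteristic polynomial of $y_n$ for the finite extension $E/F$. It is divisible by the characteristic polynomial for the extension of completions. Hence $\chi$ has at least $2^n$ roots of absolute value $|y_n|$, counted with multiplicity.

Let $S$ be an irreducible equation of $f^n(D)$. The degree of $D\to f^n(D)$ is $\mu=[E:F(y_n)]$, so $S^\mu$ divides $Q_n$. The polynomial $\chi$ is the $\mu$-th power of the minimal polynomial of $y_n$ over $F$, and this minimal polynomial divides $S(X_nY,Y)$. Therefore $\chi$ divides $Q_n(X_nY,Y)$. Applying \eqref{eq:roots} to $Q_n$, with $X_n$ in place of $X$, we get
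\[
\theta_{d^n\sigma}(Q_n)\ge2^n\big(d^n\log|y_0|-d^n\sigma\big)\ge(2d)^n\,\theta_\sigma(Q)/\delta.
\]
This is \eqref{eq:goal}.
\end{proof}

\section{Proof of Theorem \ref{absolute}}\label{final}

Here $k=2$. We first show that, for a nonhomogeneous map with a Latt\`es map at infinity, the images of the critical curve become more and more tangent to $\Pi$. The local dynamics at a point of $\Pi$ has also been used to constrain curves of height zero by Dujardin, Favre and Ruggiero \cite{DFR}. For $z\ne0$, let $[z]\in\Pi$ denote the direction of $z$.

\begin{lemma}\label{branch}
Let $f\in\Pol_d^2(\Qbar)$ be centered, with $f\ne f_d$. Suppose that the critical points of $f_\Pi$ are simple and that none lies in the postcritical set. Then there are an integer $1\le j\le d$, a critical point $\xi$ of $f_\Pi$, and a point $z(\tau)\in\Qbar((\tau))^2$ with $J_f(z(\tau))=0$, such that for all $n\ge1$:
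\begin{enumerate}
\item $z_n=f^n(z(\tau))$ has a pole of order $d^n$;
\item in a local coordinate on $\Pi$ centered at $f_\Pi^n(\xi)$, the direction $[z_n]$ vanishes to order exactly $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\ge1$ be minimal with $f_{d-j}\ne0$, and consider the binary form $\Omega=\det(f_d,f_{d-j})$ of degree $2d-j$. The two components of $f_d$ are coprime of degree $d$. So $\det(f_d,g)\ne0$ for every nonzero homogeneous map $g$ of degree less than $d$. In particular $\Omega\ne0$.

We claim that $\Omega(\xi)\ne0$ for some critical point $\xi$. If not, the squarefree form $J_{f_d}$, of degree $2d-2$, divides $\Omega$. Then $j\le2$.

Suppose that $j=2$. Then $J_{f_d}$ is a constant multiple of $\Omega$, and so lies in the ideal generated by the components of $f_d$. The local residue vanishes on this ideal, while its value on $J_{f_d}$ is $d^2$ \cite[Chapter 5]{GH}. This is a contradiction.

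Suppose that $j=1$. Then $\Omega$ is $J_{f_d}$ times a nonzero linear form. For a constant vector $z_0$, Euler's identity gives $\det(f_d,Df_d\,z_0)=d^{-1}J_{f_d}\det(z,z_0)$. So for some $z_0\ne0$ we have $\det(f_d,f_{d-1}-Df_d\,z_0)=0$, and hence $f_{d-1}=Df_d\,z_0$. The map $z\mapsto f(z-z_0)$ then has no term of degree $d-1$. By Lemma \ref{center}, its barycenter $b(f)+z_0$ is zero. This contradicts $b(f)=0$ and proves the claim.

Choose linear coordinates with $\xi=[1:0]$, and look for $z(\tau)=\tau^{-1}(1,u(\tau))$. We have $\tau^{2d-2}J_f(z)=J_{f_d}(1,u)+O(\tau^j)$, and $u=0$ is a simple root of $J_{f_d}(1,u)$. So there is a solution with $u=O(\tau^j)$. Statement (1) holds because $f$ is regular. Next,
\[
\tau^dz_1=f_d(1,u)+\tau^jf_{d-j}(1,u)+O(\tau^{j+1}).
\]
Since $\xi$ is critical, $[f_d(1,u)]$ agrees with $f_\Pi(\xi)$ to order at least $2j$. Since $\Omega(\xi)\ne0$, the second term changes the direction at order exactly $j$. This proves (2) for $n=1$. For $n\ge1$, the directions $[z_{n+1}]$ and $f_\Pi([z_n])$ agree to order at least $jd^n>j$, and $f_\Pi$ is unramified at $f_\Pi^n(\xi)$. So (2) follows by induction.
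\end{proof}

\begin{proof}[Proof of Theorem \ref{absolute}]
The upper bound is \eqref{eq:easy}. By Theorem \ref{relative}, the lower bound follows from
\begin{equation}\label{eq:target}
h_{\mend}(f_\Pi)\le C\big(\hcrit(f)+1\big).
\end{equation}
Ingram's theorem \cite{In18} states that $h_{\mend}(R)\le C(\hcrit(R)+1)$ for every rational map $R$ of degree $d$ over $\Qbar$ that is not a Latt\`es map. Only finitely many classes of Latt\`es maps of degree $d$ are not flexible \cite{Mi}. As $\hcrit(f_\Pi)\le\hcrit(f)$, we may assume that $f_\Pi$ is a flexible Latt\`es map, and that $f$ is centered with $f\ne f_d$.

\medskip
\noindent{\bf Step 1: normalization.} The map $f_\Pi$ is induced by $u\mapsto mu+u_0$ on the quotient of an elliptic curve $E$ by $\pm1$, where $d=m^2$ and $u_0\in E[2]$ \cite{Mi}. Its critical points are simple. Its postcritical set lies in the image of $E[2]$, which contains no critical point. If $E$ is given by $Y^2=w_e(X)$ with $e_1-e_2=1$, then $[f_\Pi]$ is the image of $e$ under one of four fixed morphisms. By Lemma \ref{lift}(1), it suffices to bound
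\[
\mathfrak h:=\sum_v\log^+\|e\|_v
\]
by $C(\hcrit(f)+1)$ for one such $e$.

We replace $f$ by $f^2$. This doubles $\hcrit$, by the chain rule and Proposition \ref{limit}(1). The map $f^2$ is centered by Lemma \ref{center}. It is not homogeneous: if $j\ge1$ is minimal with $f_{d-j}\ne0$, its term of degree $d^2-j$ is $(Df_d\circ f_d)\,f_{d-j}\ne0$. We keep the names $f$, $d$, $m$ for the new data. Now every point of $E[2]$ maps to a fixed point in one step. With any fixed point in $E[2]$ as origin, the map on $E$ is multiplication by $m$.

Take $j$, $\xi$ and $z(\tau)$ from Lemma \ref{branch}. The point $f_\Pi^2(\xi)$ is the image of a fixed point in $E[2]$, which we take as origin. After a linear conjugacy, $(e,f)$ is a normalized pair, $f$ is still centered, and $f_\Pi^r(\xi)=[1:0]$ for all $r\ge2$.

Put $\hat h=\hcrit(f)$ and $T=\mathfrak h+\hat h+1$. Since $h(H_e)\le C(\mathfrak h+1)$, it follows from \eqref{eq:global} and \eqref{eq:sums} that
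\begin{equation}\label{eq:T}
h(f)\le CT,\qquad \sum_v\sigma_v\le C_1T,
\end{equation}
where $C_1$ depends only on $d$.

\medskip
\noindent{\bf Step 2: a lower bound from the tangency.} Fix an integer $r\ge2$ with $d^{r-1}\ge C_1+2$. Let $Q=N_{f^r}J_f=\sum q_{\alpha\beta}x^\alpha y^\beta$, of degree $\delta=2(d-1)d^r$. By \eqref{eq:top}, the zeros of $Q^{\tp}$ are postcritical points of $f_\Pi$. So
\[
Q^{\tp}=q\,y^{\beta_0}\prod_{i=1}^3(x-e_iy)^{\beta_i},
\]
where $q\ne0$ is the coefficient of $x^{\delta-\beta_0}y^{\beta_0}$.

The polynomial $Q$ vanishes at $z_r$. By Lemma \ref{branch}, the monomial $x^\alpha y^\beta$ has order $j\beta-d^r(\alpha+\beta)$ at $z_r$. Some other monomial of $Q$ must have order at most that of $x^{\delta-\beta_0}y^{\beta_0}$. That is, there is $(\alpha,\beta)\ne(\delta-\beta_0,\beta_0)$ with $q_{\alpha\beta}\ne0$ such that $l=\delta-\alpha-\beta$ satisfies
\[
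d^rl\le j(\beta_0-\beta).
\]
If $l=0$, then $\beta<\beta_0$, which is impossible because $y^{\beta_0}$ divides $Q^{\tp}$. Hence $l\ge1$ and $\beta_0-\beta\ge d^{r-1}l$.

At each place, $\gamma(y)=\sigma-\eta$ and $\gamma(x-e_iy)=\sigma$. Therefore
\[
\gamma(Q^{\tp})\le\log|q|+\delta\sigma-\beta_0\eta+c\delta,\qquad
\gamma(Q)\ge\log|q_{\alpha\beta}|+(\delta-l)\sigma-\beta\eta.
\]
Subtract, sum over all places, and use the product formula and \eqref{eq:T}:
\[
\sum_v\theta_v(Q)\ge l\big(d^{r-1}\mathfrak h-C_1T\big)-C\delta.
\]
Since $l\ge1$ and the left side is nonnegative, we conclude that
\begin{equation}\label{eq:lower}
(C_1+2)\mathfrak h-C_1T\le\sum_v\theta_v(Q)+C\delta.
\end{equation}

\medskip
\noindent{\bf Step 3: an upper bound from the expansion.} Let $Q_n=N_{f^n}Q$, of degree $d^n\delta$. Then $\hat h_f(Q_n)=d^{2(n+r)}\hat h$. So \eqref{eq:canonical} and \eqref{eq:T} give
\[
h(Q_n)\le d^{2(n+r)}\hat h+Cd^n\delta T.
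\]
Sum Proposition \ref{expansion} over all places, and use $h(Q_n^{\tp})\ge0$. We get
\[
\sum_v\theta_v(Q)\le C_2\,2^{-n}\delta^2T+C_{n,r}(\hat h+1),
\]
where $C_2$ depends only on $d$. Fix $n$ with $C_22^{-n}\delta^2\le1$. Both $r$ and $n$ now depend only on $d$. Combining with \eqref{eq:lower} gives
\[
(C_1+2)\mathfrak h\le(C_1+1)T+C(\hat h+1).
\]
As $T=\mathfrak h+\hat h+1$, this yields $\mathfrak h\le C(\hat h+1)$, and \eqref{eq:target} follows.
\end{proof}

\end{document}
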